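\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ld}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sg}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\hh}{\mathfrak h}
\newcommand{\FF}{\mathfrak F}
\newcommand{\KK}{\mathfrak K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}

\begin{document}

\title[Weak-coupling limit of Bose and Fermi gases]{On the weak-coupling limit of Bose and Fermi gases: the fluctuating quantum Boltzmann and Landau equations}
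\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bosons or fermions in $\R^3$ with a weak repulsive pair interaction. The gas is in thermal equilibrium at fugacity $z<1$ and evolves by the Schr\"odinger equation. We prove that, for all kinetic times, the fluctuations of its Wigner function converge to the classical Gaussian Markov process that solves the fluctuating quantum Boltzmann equation. The convergence holds for joint characteristic functions at arbitrary times and in arbitrary operator order. A subsequent semi-classical limit gives the fluctuating Landau equation. The proof rests on a smoothing estimate for the interacting dynamics up to the kinetic time, and on the invariance of a class of outgoing correlations.
\end{abstract}
\maketitle

\section{Introduction}

The kinetic equation of Nordheim \cite{N} and of Uehling and Uhlenbeck \cite{UU} is the middle link of a chain of two limits:
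$$\text{many-body Schr\"odinger}\ \xrightarrow{\ \text{weak coupling}\ }\ \text{quantum Boltzmann}\ \xrightarrow{\ \hbar\to0\ }\ \text{Landau}.$$
He, Lu and Pulvirenti \cite{HLP} justified the second arrow for spatially homogeneous weak solutions, which are assumed isotropic when statistics are present. With Zhou \cite{HLPZ} they treated smooth solutions on a short time interval. Their collision kernel is the one that the first arrow is expected to produce.

Much less is known about the first arrow. Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP1,BCEP2} analysed the perturbation series term by term. The derivations in \cite{ESY,CH} assume a property of the many-body solution, and \cite{CC} concerns a different scaling. Lukkarinen and Spohn \cite{LS1} proposed to study time correlations in equilibrium, and did so for the classical lattice Schr\"odinger field \cite{LS2}. The closest quantum result is that of Madsen, Nam, Spohn and Tran \cite{MNST}. For lattice fermions in dimension $d\ge4$ and short kinetic times they find the limit of $\la a^\dagger a(t)\ra$, which is governed by the collision frequency alone.

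Kinetic theory makes a far more complete prediction. The equilibrium fluctuations of the phase-space density should form a classical Markov process. Its drift should be the linearized Boltzmann operator, and its noise should be created by the collisions \cite{BZ,KS}. For classical hard spheres, Bodineau, Gallagher, Saint-Raymond and Simonella proved this for all times, first for the covariance \cite{BGSS1} and then for the process \cite{BGSS2}. Here we prove it for continuous Bose and Fermi gases in three dimensions, and follow the process through both arrows.

\subsection{Setting of the problem}

\subsubsection{The particle system}
Let $\theta=1$ for bosons and $\theta=-1$ for fermions. We assume:
\begin{enumerate}
\item[(A1)] $V\ge0$ is a radial Schwartz function on $\R^3$, and $\widehat V(q)=\int e^{-iq\cdot x}V(x)\dd x$;
\item[(A2)] $\beta>0$ and $0<z<1$.
\end{enumerate}
On the Fock space over $L^2(\R^3)$, with number operator $\mathcal N$, put
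$$H_L=\dG\Big(-\frac\Delta2+\frac{|x|^2}{L^2}\Big)+\ld\mathcal V,\qquad \mathcal V=\sum_{i<j}V(x_i-x_j),\qquad \rho_L=\frac{z^{\mathcal N}e^{-\beta H_L}}{Z_L},$$
and $\omega_L={\rm Tr}(\rho_L\,\cdot\,)$. The trap serves only to define the thermodynamic limit $L\to\infty$. The mean free time and the mean free path are of order $\ld^{-2}$. For real $\vp\in\mathcal S(\R^6)$ let $O_\vp$ be the second quantization of the Weyl operator with symbol $\vp(\ld^2x,p)$. The \emph{fluctuation field} is the self-adjoint operator
$$F_t(\vp)=(2\pi)^{3/2}\ld^3\,e^{itH_L/\ld^2}\big(O_\vp-\omega_L(O_\vp)\big)e^{-itH_L/\ld^2}.$$

\subsubsection{The kinetic equations}
Write $\tilde f=1+\theta f$. For $e\in\mathbb S^2$ let $v'=v-((v-v_*)\cdot e)e$ and $v_*'=v_*+((v-v_*)\cdot e)e$. With $\widehat\phi=(128\pi^5)^{-1/2}\widehat V$, the kernel of \cite{HLP} is
$$B^\vep=\frac{|(v-v_*)\cdot e|}{\vep^4}\Big(\widehat\phi\Big(\frac{|v-v'|}\vep\Big)+\theta\,\widehat\phi\Big(\frac{|v-v_*'|}\vep\Big)\Big)^2 .$$
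In our units the collision operator and its equilibrium are
$$Q(f)=\int B^1\big(f'f_*'\tilde f\tilde f_*-ff_*\tilde f'\tilde f_*'\big)\dd e\dd v_*,\qquad n(v)=\frac1{z^{-1}e^{\beta|v|^2/2}-\theta}.$$
With $\Delta\vp=\vp'+\vp_*'-\vp-\vp_*$, the transpose of the linearization $Q'(n)$ is
$$\LL\vp=\frac1{\tilde n}\int B^1n_*\tilde n'\tilde n_*'\,\Delta\vp\dd e\dd v_* .$$
Since $\int B^1\dd e$ is bounded, $\LL$ is bounded, self-adjoint and nonpositive on $L^2(n\tilde n\dd v)$. Let $S(t)=e^{t(v\cdot\nabla_x+\LL)}$, and let $\zeta$ be the stationary centred Gaussian process with
\begin{equation}\label{cov}
\E\,\zeta_s(\psi)\zeta_t(\vp)=\int\psi\,\big(S(t-s)\vp\big)\,n\tilde n\dd x\dd v,\qquad s\le t.
\end{equation}
It is the stationary solution of the fluctuating quantum Boltzmann equation
$$\partial_t\zeta+v\cdot\nabla_x\zeta=Q'(n)\zeta+\dot\xi,\eqno({\rm FQB})$$
where $\dot\xi$ is Gaussian and white in time, with variance $\frac12\int B^1nn_*\tilde n'\tilde n_*'(\Delta\vp)^2$ on a test function $\vp$.

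Next let $M=e^{-|v|^2/2}$, $\mathsf a(y)=|y|^{-1}({\rm I}-y\otimes y/|y|^2)$ and $\kappa=2\pi\int_0^\infty r^3\widehat\phi(r)^2\dd r$. The linearized Landau operator is
$$\LL_{\rm L}\vp=\frac\kappa M\nabla\cdot\int\mathsf a(v-v_*)MM_*\big(\nabla\vp-(\nabla\vp)_*\big)\dd v_* .$$
The stationary solution $\zeta^{\rm L}$ of the fluctuating Landau equation, Eq.(FL), is defined by \eqref{cov} with $\LL_{\rm L}$ and $M$ in place of $\LL$ and $n\tilde n$.

\subsection{Basic notations}
We write $\la x\ra=(1+|x|^2)^{1/2}$. Constants $C$ depend only on $V,\beta,z$ unless a subscript says otherwise, and may change from line to line. \emph{Schur's test} is the fact that an integral operator is bounded if the row and column integrals of the modulus of its kernel are bounded.

\subsection{Main results, difficulties and strategies}

\begin{theorem}\label{T1}{\rm[From the Schr\"odinger equation to Eq.(FQB)]}
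Assume {\rm(A1)} and {\rm(A2)}. For all $m\ge1$, all $t_1,\dots,t_m\in\R$ and all real $\vp_1,\dots,\vp_m\in\mathcal S(\R^6)$,
\begin{equation}\label{main}
\lim_{\ld\to0^+}\limsup_{L\to\infty}\Big|\omega_L\Big(e^{iF_{t_1}(\vp_1)}\cdots e^{iF_{t_m}(\vp_m)}\Big)-\E\,e^{i\sum_j\zeta_{t_j}(\vp_j)}\Big|=0 .
\end{equation}
In the same sense, $\omega_L(F_{t_1}(\vp_1)F_{t_2}(\vp_2))$ converges to $\E\,\zeta_{t_1}(\vp_1)\zeta_{t_2}(\vp_2)$.
\end{theorem}

\begin{theorem}\label{T2}{\rm[From the Schr\"odinger equation to Eq.(FL)]}
Assume {\rm(A1)}, take $\beta=\vep^2$ and $z=\vep^3$, and put $F^\vep_t(\vp)=\vep^6F_{t/\vep^3}\big(\vp(\vep^4\,\cdot\,,\vep\,\cdot\,)\big)$. For $t_j,\vp_j$ as above and both statistics,
$$\lim_{\vep\to0^+}\limsup_{\ld\to0^+}\limsup_{L\to\infty}\Big|\omega_L\Big(e^{iF^\vep_{t_1}(\vp_1)}\cdots e^{iF^\vep_{t_m}(\vp_m)}\Big)-\E\,e^{i\sum_j\zeta^{\rm L}_{t_j}(\vp_j)}\Big|=0 .$$
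\end{theorem}

\begin{remark}
The times in \eqref{main} need not be ordered. By Fourier inversion, the exponentials can be replaced by functions $g_j(F_{t_j}(\vp_j))$ with $\widehat g_j\in L^1$. Hence successive smooth measurements of the field do not disturb one another in the limit, and their outcomes follow the classical process. The noise in Eq.(FQB) comes from the Hamiltonian dynamics alone.
\end{remark}

\begin{remark}
The theorems concern equilibrium fluctuations and finite-dimensional distributions, and the limits are taken in the order shown. We do not derive the nonlinear equation far from equilibrium. The restrictions $z<1$ and $V\ge0$ enter only through the properties of the Gibbs state.
\end{remark}

The difficulty is that the interaction, of size $\ld$, acts for a time $\ld^{-2}$. We expand observables in Wick polynomials of the \emph{interacting} Gibbs state, as in \cite{LM,LP}. The field $F_0(\vp)$ has two legs, and each collision adds two more. The argument has three parts.

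\smallskip
\noindent$\bullet$ \emph{Smoothing.} Legs are created close to each other and then disperse. For the free flow this gives Kato smoothing estimates \cite{K}, in the many-body form of Iorio and O'Carroll \cite{IO}. We transfer one of them to the interacting flow, up to time $\ld^{-2}$, by a recursion in the number of legs (Proposition \ref{P:smooth}). The combination of unitarity with a subdivision of time is borrowed from Erd\H os and Yau \cite{EY}.

\noindent$\bullet$ \emph{Outgoing correlations.} In the spirit of Lax and Phillips \cite{LaP}, we single out the polynomials whose legs will not meet again. They are asymptotically orthogonal to the two-leg observables. We show that their closure is invariant for a fixed kinetic time, and hence for all times.

\noindent$\bullet$ \emph{Gaussianity.} The outgoing part of $F_t(\vp)$ has size of order one and is the noise. Its partial contractions vanish, which forces Gaussian moments as in \cite{NP}. We pass from moments of the approximation to exponentials of the true field by comparing left and right multiplications, a device from \cite{Co}.

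\subsection{Organization of the paper}
Section 2 sets up the Wick calculus and proves the smoothing estimate. Section 3 studies outgoing correlations and identifies the collision operator. Theorems \ref{T1} and \ref{T2} are proved in Sections 4 and 5. The bounds on the Gibbs state are proved in the Appendix.

\section{Preliminary lemmas on the equilibrium dynamics}

\subsection{Wick polynomials}
Put $\Phi(+,x)=a^\dagger(x)$ and $\Phi(-,x)=a(x)$. A \emph{kernel of level $k$} is a function $\psi$ of $k$ \emph{legs} $(\sg_j,x_j)$, symmetric for bosons and antisymmetric for fermions. It defines the normal ordered polynomial
$$[\psi]=(k!)^{-1/2}\sum_{\sg_1,\dots,\sg_k}\int\psi\,{:}\Phi(\sg_1,x_1)\cdots\Phi(\sg_k,x_k){:}\dd x_1\cdots\dd x_k .$$
All legs are Fourier transformed with the same convention, so a leg $(-,p)$ annihilates momentum $-p$. Let
$$\hh=L^2(\{\pm\}\times\R^3,\,w\dd p),\qquad w(+,p)=1,\quad w(-,p)=\la p\ra^{-10},$$
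and let $\FF_k\subset\hh^{\otimes k}$ be the space of kernels of level $k$. In estimates we identify $\hh$ with $L^2$ by multiplication with $w^{1/2}$, and $x_j$ means $i\nabla_{p_j}$ after this identification. The operators $b^\dagger_\sg(x)$ and $b_\sg(x)$ create and remove a leg. They act on kernels, by multiplication and differentiation of the symbol $[\psi]$.

\begin{proposition}\label{P:gibbs}
For all sufficiently small $\ld$ the following hold.

{\rm(a)} The functions $\omega_L(a^\dagger(y_1)\cdots a^\dagger(y_m)a(x_m)\cdots a(x_1))$ and their derivatives of order at most $30$ in each variable are bounded uniformly in $L\ge1$ and converge pointwise as $L\to\infty$. The limit $\omega$ is invariant under translations and rotations.

{\rm(b)} The connected parts $\kappa_m$ of the limits have Fourier transforms $\delta(p_1+\dots+p_{2m})\widetilde\kappa_m$, and
$$|\partial^\alpha\widetilde\kappa_m|\le\ld^{m-1}((2m)!)^C\prod_j\la p_j\ra^{-30}$$
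for derivatives of order $|\alpha|\le30$ tangent to the constraint. The occupation function $n_\ld$, defined by $\omega(a_p^\dagger a_{q})=n_\ld(p)\delta(p-q)$, satisfies $|\partial^\alpha(n_\ld-n)|\le C\ld\la p\ra^{-30}$.
\end{proposition}

This is proved in the Appendix. Let $K=\sum_{m\ge1}K_m$, where $K_m$ removes $2m$ legs and contracts them with $\kappa_m$, so that $\omega([\psi])$ is the level zero component of $e^K\psi$. The \emph{Wick polynomial} with kernel $\psi$ is
$$W\psi=[e^{-K}\psi].$$

Fix a sequence $L\to\infty$, which may depend on $\ld$, and a free ultrafilter on it. Let $\mathcal H$ be the corresponding ultraproduct of the spaces of Hilbert--Schmidt operators on Fock space, and let $\Omega=\rho_L^{1/2}$. We identify a polynomial $X$ with the vector $(X\Omega)_L\in\mathcal H$, so that $\la X,Y\ra=\omega(X^*Y)$. Conjugation by $e^{itH_L}$ defines a unitary group $U(t)$ on $\mathcal H$. It acts as the Heisenberg evolution, because $\Omega$ commutes with $H_L$. No constant below depends on the sequence. It therefore suffices to prove Theorem \ref{T1} with $\limsup_L$ replaced by the limit along the ultrafilter, and with $\ld\to0$ along a sequence.

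For Schwartz kernels we have the \emph{diagram formula}. Up to signs and the factors $(k_i!)^{-1/2}$, the moment $\omega(W\psi_1\cdots W\psi_r)$ is a sum over all partitions of the legs in which no block lies within a single $\psi_i$. A block with two legs is contracted with the ordered two-point function, and a block with $2m\ge4$ legs with $\kappa_m$. Indeed, for commuting or Grassmann sources $f_i$,
$$\omega\Big(\prod_i{:}e^{\Phi(f_i)}{:}\,e^{-K(f_i)}\Big)=\exp\Big\{\sum_{i<j}c(f_i,f_j)+K\Big(\sum_if_i\Big)-\sum_iK(f_i)\Big\},$$
where $c$ is the contraction produced by normal ordering.

Split the legs of a block into two nonempty groups. By Proposition \ref{P:gibbs} and Schur's test, the block is then a bounded operator between tensor powers of $\hh$, and
\begin{equation}\label{block}
\text{its norm is at most $C$ if $m=1$, and at most $\ld((2m)!)^C$ if $m\ge2$.}
\end{equation}
Take $r=2$ and note that there are at most $(k+k')!$ partitions. We find that $W$ extends boundedly to every $\FF_k$, and that
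\begin{gather}
\|W\psi\|\le C^k\|\psi\|\qquad\text{if }\psi\in\FF_k\text{ and }\ld(k!)^C\le1,\label{W1}\\
\big|\la W\psi',W\psi\ra-\delta_{kk'}\la\psi',N_\ld^{\otimes k}\psi\ra\big|\le C_{k,k'}\ld\|\psi'\|\|\psi\|.\label{W2}
\end{gather}
Here $N_\ld$ multiplies by $1+\theta n_\ld$ on legs $+$, and by $n_\ld/w$ on legs $-$.

\subsection{Dispersive estimates}
The Hartree--Fock energy of a kernel is $E=\sum_j\sg_jh(p_j)$, where
$$h(p)=\frac{|p|^2}2+\frac{\ld}{(2\pi)^3}\int\big(\widehat V(0)+\theta\widehat V(p-q)\big)n_\ld(q)\dd q .$$
The function $h$ is even, and every derivative of $h-|p|^2/2$ is $O(\ld)$. For a pair of legs define
$$R_{ij}=m_{ij}^{1/2}\la x_i-x_j\ra^{-2},\qquad m_{ij}=\begin{cases}1,&\sg_i=\sg_j,\\ \min\{1,|p_i+p_j|\},&\sg_i\ne\sg_j.\end{cases}$$
The two factors commute. For a triple $I$ of legs let $\Lambda_I=(1+\sum_{i<j\in I}|x_i-x_j|^2)^{-1}$. Every triple contains two legs of equal sign. Hence $\Lambda_I$ is a sum of the $R_{ij}$, $i,j\in I$, multiplied by bounded operators, which can be put on either side.

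\begin{lemma}\label{L:disp}
On $\hh^{\otimes k}$, with $C$ independent of $k$, we have for distinct $i,j,l$ and all $y\in\R^3$
\begin{equation}\label{D1}
\big\|\la x_i-x_j\ra^{-2}e^{i\tau E}\la x_i-x_l-y\ra^{-2}\big\|\le C\la\tau\ra^{-3/2}.
\end{equation}
For any two pairs $ij$ and $lm$,
\begin{gather}
\|R_{ij}e^{i\tau E}\psi\|_{L^2_\tau}\le C\|\psi\|,\qquad\Big\|\int e^{-isE}R_{ij}G(s)\dd s\Big\|\le C\|G\|_{L^2_s},\label{D2}\\
\Big\|R_{ij}\int_0^se^{i(s-s')E}R_{lm}G(s')\dd s'\Big\|_{L^2_s(0,\infty)}\le C\|G\|_{L^2_s}.\label{D3}
\end{gather}
In \eqref{D2}, $E$ may be replaced by the energy of any set of legs containing $i$ and $j$.
\end{lemma}

\begin{proof}
Let $g$ be uniformly convex on $\R^3$ with bounded derivatives of orders two to four. Then $\|e^{i\tau g(D)}\|_{L^1\to L^\infty}\le C|\tau|^{-3/2}$ for $|\tau|\ge1$. To see this, cut into dyadic shells around the unique critical point of the phase, and integrate by parts three times on each shell of radius larger than $|\tau|^{-1/2}$. Since $\la x\ra^{-2}\in L^2$, it follows that
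\begin{equation}\label{D0}
\|\la x-y\ra^{-2}e^{i\tau g(D)}\la x-y'\ra^{-2}\|\le C\la\tau\ra^{-3/2}.
\end{equation}
In \eqref{D1}, the evolution of each leg other than $i$ commutes with one of the two weights and can be moved outside. What remains is \eqref{D0} for leg $i$, at fixed $x_j$ and $x_l$.

Next consider $R_{ij}e^{i\tau E}R_{ij}$ at fixed signs and fixed $q=p_i+p_j$. For equal signs the relative energy $\pm(h(q/2+p)+h(q/2-p))$ is covered by \eqref{D0}. For opposite signs it is $\pm g$, with $g(p)=h(p+q/2)-h(p-q/2)$. Then $q\cdot\nabla g\ge|q|^2/2$, and the derivatives of $g$ of positive order are $O(|q|)$. Two integrations by parts in the direction of $q$ give
$$\Big|\int\overline{u_1}u_2e^{i\tau g}\dd p\Big|\le C\la\tau|q|\ra^{-2}\|u_1\|_{H^2}\|u_2\|_{H^2}.$$
So the norm at fixed $q$ is at most $C\min\{1,|q|\}\la\tau|q|\ra^{-2}$. In both cases it is integrable in $\tau$, uniformly in $q$. Young's inequality gives \eqref{D3} for equal pairs, and the $TT^*$ argument gives \eqref{D2}.

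For pairs with one common leg, \eqref{D3} follows from \eqref{D1}. For disjoint pairs, move $R_{ij}$ and the evolution of all legs except $l,m$ to the right of $R_{lm}$. The second inequality in \eqref{D2} bounds the squared norm at time $s$ by $C\int_0^s\|R_{ij}e^{i(s-s')E}G(s')\|^2\dd s'$. Now integrate in $s$ and use the first inequality.
\end{proof}

Let $R:\FF_k\to\hh^{\otimes k}$ be the restriction of $R_{12}$. Its adjoint $R^*$ is $R_{12}$ followed by (anti)symmetrization, which is an average of signed permutations. Thus \eqref{D2} and \eqref{D3} hold for $R$ and $R^*$, with constants independent of $k$.

\subsection{The generator}
Without the trap, $i[H_L,\cdot\,]$ acts on normal ordered kernels as
\begin{multline}\label{delta}
\delta=\frac i2\sum_j\sg_j|p_j|^2+i\ld\sum_\sg\sg\iint V(x-y)\Big\{b_+^\dagger(y)b_-^\dagger(y)b_\sg^\dagger(x)b_\sg(x)\\
+\tfrac12b_\sg^\dagger(x)b_\sg^\dagger(y)b_\sg(y)b_\sg(x)\Big\}\dd x\dd y .
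\end{multline}
This uses only the canonical (anti)commutation relations. On Wick kernels it acts as $\mathcal G=e^K\delta e^{-K}$.

We need \eqref{delta} as an identity in $\mathcal H$. If $\psi$ is a Schwartz kernel, then $\delta\psi$ has finite norm $\|\delta\psi\|_*$, where $\|\chi\|_*=\|\prod_j\la x_j\ra^2\chi\|$. By Proposition \ref{P:gibbs}(a), the forms $\omega_L([\chi]^*[\chi'])$ are bounded in this norm, uniformly in $L$, and converge. The commutator of $[\psi]$ with the trap is $L^{-2}$ times a fixed polynomial. Letting $L\to\infty$ in the finite volume identities gives
\begin{equation}\label{heis}
\omega([\delta\psi])=0,\qquad U(t)W\psi-W\psi=\int_0^tU(s)W\mathcal G\psi\dd s .
\end{equation}

\begin{lemma}\label{L:gen}
We have $\mathcal G=iE+\mathcal A$ with $\mathcal A=\ld(A_++A_0+A_-)+\ld^2A_{\rm r}$. The operators $A_+,A_0,A_-$ change the level by $2,0,-2$, and $A_{\rm r}$ lowers it.

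{\rm(a)} $A_+$ is the second quantization of the map $a_+:\hh\to\hh^{\otimes3}$ that sends a leg $(\sg,p_0)$ to legs $(\sg,p_1),(+,p_2),(-,p_3)$, with kernel a constant times
\begin{equation}\label{aplus}
\sg\,\delta(p_1+p_2+p_3-p_0)\,\widehat V(p_1-p_0)\Big(\frac{w(\sg,p_1)}{w(\sg,p_0)}\Big)^{1/2}\la p_3\ra^{-5}.
\end{equation}
$A_-$ is the second quantization of a map $a_-:\hh^{\otimes3}\to\hh$ that conserves momentum. Its kernel has bounded tangential derivatives of orders at most two. The operators $\Lambda_{123}^{-1}a_+$ and $a_-\Lambda_{123}^{-1}$ are bounded.

{\rm(b)} On $\FF_k$ we have $A_+=R^*a$ and $A_0=R^*a'R$, with $\|a\|+\|a'\|\le Ck^C$. Moreover
$$\|A_-\psi\|+\|A_+^*\psi\|\le Ck^C\|R\psi\|,\qquad\|A_{\rm r}\psi\|\le(k!)^C\|R\psi\| .$$
\end{lemma}

\begin{proof}
{\bf Step 1. The terms.} Conjugation by $e^K$ replaces each $b^\dagger$ in \eqref{delta} by $b^\dagger+[K,b^\dagger]$. After normal ordering, each creator either survives or is attached to a cumulant, whose remaining legs become annihilators. The terms without a surviving creator add up to zero, because the level zero component of $\mathcal G\psi$ is $\omega([\delta e^{-K}\psi])=0$ for every $\psi$.

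The contribution of $K_1$ is the substitution
$$b_+^\dagger\to b_+^\dagger+n_\ld b_-,\qquad b_-^\dagger\to b_-^\dagger+\theta n_\ld b_+ .$$
The terms with one creator and one annihilator give $iE$. Those with four legs give $\ld(A_++A_0+A_-)$. Equivalently, Wick order everything in the quasi-free state with occupation $n_\ld$. Then $A_+,A_0,A_-$ are the terms with one, two and three contractions in the commutator with the quartic part of $i\mathcal V$.

Every other term contains some $K_m$ with $m\ge2$, and so has an extra factor $\ld$. It has at most two creators and at least three annihilators. These terms form $\ld^2A_{\rm r}$.

{\bf Step 2. Boundedness.} By Proposition \ref{P:gibbs}, a cumulant maps the legs it removes boundedly into the legs by which it is attached, even after we extract a factor $\la p\ra^{-10}$ from each of the latter. Call these legs virtual inputs. It remains to bound the bare vertex in \eqref{delta}.

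Each of its two sites $x,y$ carries two legs. Up to signs their momenta are $p$ and $p+q$, where $q$ is the argument of $\widehat V$. Call a site transparent if it has one output and one genuine input. These have the same sign, so their weights cancel up to a factor $\la q\ra^5$. Any other site has an output of sign $-$ or a virtual input, and yields a factor $\la q\ra^5\la p\ra^{-5}$. The kernel is therefore dominated by $C\la q\ra^{-5}\prod\la p\ra^{-5}$, with the product over the sites that are not transparent. If all inputs or all outputs are fixed, the free momenta are among those appearing in this bound. So Schur's test applies.

Multiplication by $x_i-x_j$, for two inputs or two outputs, differentiates the kernel tangentially. Route this variation of momentum along a path in the connected diagram. The derivative then falls on $\widehat V$, on a cumulant or on a weight, and the majorant is unchanged. This proves (a), and the bounds on $A_\pm$ and $A_+^*$ follow. It also proves the bound on $A_{\rm r}$, since the cumulant bounds, the number of terms and the combinatorial factors on $\FF_k$ are all at most $(k!)^C$.

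{\bf Step 3. Pairs of opposite sign.} For $A_0$ we still have to extract the factor $m_{12}$. A pair of opposite signs enters $A_0$ in two ways. It can be absorbed by $(n_\ld b_-)(x)b_+(x)-b_-(x)(n_\ld b_+)(x)$. Or it can be scattered by $\theta V(x_1-x_2)\big(\sg_2n_\ld(p_1)+\sg_1n_\ld(p_2)\big)$. Both expressions contain the factor $n_\ld(p_1)-n_\ld(p_2)$. As $n_\ld$ is even, this factor and its derivatives at fixed $p_1+p_2$ are $O(m_{12})$, and division by $m_{12}$ preserves the majorant of Step 2. The vertex conserves $m_{12}$, so $A_0=R^*a'R$.
\end{proof}

Since $\mathcal A$ is bounded on each level, \eqref{heis} and density give Duhamel's formula. If $\psi$ has finitely many levels and is a mild solution of $\psi'=iE\psi+g$ with $g\in L^1$, then
\begin{equation}\label{duh}
W\psi(t)=U(t)W\psi(0)+\int_0^tU(t-s)W(g-\mathcal A\psi)(s)\dd s .
\end{equation}

\subsection{A smoothing estimate for the interacting dynamics}
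The next estimate gains a factor $\ld$ over the triangle inequality.

\begin{proposition}\label{P:smooth}
There is $C$ with the following property. For every $k\ge2$, all $\ld\le\ld_k$, all $T\le\ld^{-2}$ and all $G\in L^2(0,T;\hh^{\otimes k})$,
$$\Big\|\int_0^TU(T-s)WR^*G(s)\dd s\Big\|\le C^k\|G\|_{L^2}.$$
\end{proposition}

\begin{proof}
Let $s_k(T)$ be the best constant. It is nondecreasing in $T$. Unitarity and the Cauchy--Schwarz inequality give $s_k(NT)\le\sqrt N\,s_k(T)$ for integers $N$.

Let $\|G\|_{L^2}=1$ and $\chi(s)=\int_0^se^{i(s-s')E}R^*G(s')\dd s'$. By Lemma \ref{L:disp}, $\sup\|\chi\|+\|R\chi\|_{L^2}\le C$. By \eqref{duh},
$$\int_0^TU(T-s)WR^*G\dd s=W\chi(T)+\int_0^TU(T-s)W\mathcal A\chi\dd s .$$
Assume $\ld((k+2)!)^C\le1$, and use \eqref{W1} and Lemma \ref{L:gen}(b). The term $\ld A_+\chi=\ld R^*a\chi$ contributes at most $C^k\ld\sqrt T\,s_{k+2}(T)$. The other terms of $\mathcal A\chi$ contribute at most $C^k\ld\sqrt T\|R\chi\|_{L^2}\le C^k$. Hence, for some integer $C_0$,
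$$s_k(T)\le C_0^k\big(1+\ld\sqrt T\,s_{k+2}(T)\big),\qquad s_k(T)\le C_0^k\sqrt T,$$
where the second bound is the triangle inequality.

We use shorter time steps at higher levels. Put $N_k=(2C_0)^{2k}$, $T_k=\ld^{-2}/N_k$ and $X_k=\sqrt{N_k}\,s_k(T_k)$. Subdivision gives $s_k(\ld^{-2})\le X_k$ and $s_{k+2}(T_k)\le X_{k+2}/\sqrt{N_k}$. Therefore
$$X_k\le(2C_0^2)^k+2^{-k}X_{k+2},\qquad X_k\le C_0^k/\ld .$$
Iterating the first inequality $J$ times yields
$$X_k\le\sum_{j<J}2^{-j^2}(2C_0^2)^{k+2j}+2^{-J^2}C_0^{k+2J}\ld^{-1}.$$
Take $J=\lceil2\sqrt{\log(1/\ld)}\,\rceil$. For fixed $k$ and small $\ld$, all levels used satisfy the assumption above, and the last term is at most $1$.
\end{proof}

\section{Outgoing correlations and the collision operator}

\subsection{Definitions}
Call a kernel \emph{real} if it has equally many legs of each sign and $[\psi]$ is formally self-adjoint. The real kernels form a closed real subspace of $\FF_k$, in which the Schwartz kernels are dense. This subspace is preserved by $e^{isE}$ and $A_\pm$, because $\delta$ and $K$ commute with taking adjoints and conserve charge. For a set $S$ of legs put $P_S=\sum_{j\in S}p_j$, and let $P$ be the total momentum. Let $\chi_\eta(q)=e^{-|q|^2/\eta^2}$.

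\begin{definition}
A bounded family $\psi=\psi^\ld$ of real kernels of level $k\ge2$ is \emph{admissible} if
\begin{enumerate}
\item[(C1)] $\lim_{\ld\to0}\|1_{\{|P|>\eta\}}\psi\|=0$ for every $\eta>0$;
\item[(C2)] $\lim_{\eta\to0}\limsup_{\ld\to0}\sup_c\|\chi_\eta(P_S-c)\psi\|=0$ for every nonempty proper subset $S$ of legs;
\item[(C3)] $\lim_{r\to\infty}\limsup_{\ld\to0}\|1_{\{|p_1|>r\}}\psi\|=0$.
\end{enumerate}
It is \emph{outgoing} if in addition $k\ge4$ and
\begin{enumerate}
\item[(C4)] $\lim_{\ld\to0}\int_0^\infty\|Re^{i\tau E}\psi\|^2\dd\tau=0$.
\end{enumerate}
Let $\OO$ be the closure, in the seminorm $\limsup_{\ld\to0}\|\cdot\|_{\mathcal H}$, of the finite sums of families $W\psi$ with $\psi$ outgoing.
\end{definition}

In this section $T=t_0\ld^{-2}$, where $t_0\le1$ will be fixed in Proposition \ref{P:step}. A path $\psi(s)$, $0\le s\le T$, is admissible or outgoing if the conditions hold uniformly in $s$.

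Up to a factor depending on $k$, $A_+\psi$ is the (anti)symmetrization of $(a_+\otimes1)\psi$. We label the \emph{parent} leg $0$, the \emph{new} legs $1,2,3$, and the \emph{old} legs $4,\dots,k+2$. For $A\in\{A_-,A_+^*\}$ write
$$Ae^{i\tau E}A_+=D_0(\tau)+D_1(\tau)+D_2(\tau)+D_3(\tau),$$
where $D_c$ collects the terms in which exactly $c$ of the three legs absorbed by $A$ are new.

If $c\ge1$, choose an absorbed new leg $i$, another absorbed leg $j$, and a new leg $l\notin\{i,j\}$. Lemma \ref{L:gen}(a) and \eqref{D1} then give
\begin{equation}\label{Dc}
\|D_c(\tau)\|_{\FF_k\to\FF_k}\le C_k\la\tau\ra^{-3/2}.
\end{equation}
By Wick's theorem for $b$ and $b^\dagger$, we have $D_3(\tau)=\dG(\gamma_\tau)e^{i\tau E}$, where $\gamma_\tau$ is the restriction of $Ae^{i\tau E}A_+e^{-i\tau E}$ to one leg. It is a multiplication operator in $(\sg,p)$, bounded by $C\la\tau\ra^{-3/2}$. Define
$$\Theta^A=\int_0^\infty\dG(\gamma_\tau)\dd\tau\quad\text{on }\FF_k,\ k\ge4,\qquad\Theta^A=\int_0^\infty Ae^{i\tau E}A_+e^{-i\tau E}\dd\tau\quad\text{on }\FF_2 .$$
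On $\FF_2$ only $D_2$ and $D_3$ occur. We write $\Theta=\Theta^{A_-}$; this operator preserves real kernels. The following linear bound in $k$ is essential:
\begin{equation}\label{lin}
\|\Theta^A\|_{\FF_k\to\FF_k}\le Ck .
\end{equation}

\subsection{The collision operator}
Let $\KK=L^2(\la v\ra^{-10}\dd\xi\dd v)$, and define an isometry $J_\ld:\KK\to\FF_2$ by
$$[J_\ld u]=\ld^{-3}\iint u(q/\ld^2,v)\,a^\dagger_{v+q}a_v\dd q\dd v .$$
Let $\widehat\vp$ be the unitary Fourier transform of $\vp$ in $x$. Then, in $\mathcal H$,
\begin{equation}\label{FJ}
F_0(\vp)=WJ_\ld u^\ld,\qquad u^\ld(\xi,v)=\widehat\vp(\xi,v+\ld^2\xi/2)\to\widehat\vp\quad\text{in }\KK .
\end{equation}

\begin{lemma}\label{L:two}
As $\ld\to0$, the operators $S_\ld(t)=J_\ld^{-1}e^{t\ld^{-2}(iE+\ld^2\Theta)}J_\ld$ converge strongly on $\KK$ to $e^{t(i\xi\cdot v+\LL)}$, locally uniformly in $t\ge0$.
\end{lemma}

\begin{proof}
In these variables $\ld^{-2}E$ is multiplication by $\ld^{-2}(h(v+\ld^2\xi)-h(v))$, which tends to $\xi\cdot v$. At fixed $\xi$, the operator $A_-e^{i\tau E}A_+e^{-i\tau E}$ is built from the kernels of Lemma \ref{L:gen} at total momentum $\ld^2\xi$. These converge pointwise, under the majorants found there, to the kernels with $\ld=0$ and total momentum zero. By dominated convergence and \eqref{Dc}, $J_\ld^{-1}\Theta J_\ld$ converges strongly to a bounded operator $\Theta_0$ acting on $v$ only. By the Dyson series it remains to show that $\Theta_0\vp=\LL\vp$ for $\vp\in C_c^\infty(\R^3)$. The semigroups then agree, since $\KK$ embeds continuously in $L^2(n\tilde n\dd\xi\dd v)$.

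Let $\mathsf M=\widehat V(p_1-p_3)+\theta\widehat V(p_1-p_4)$ and ${\rm d}\mu=\delta(p_1+p_2-p_3-p_4)\dd p_1\cdots\dd p_4$. Then
$$\mathcal V=\tfrac14(2\pi)^{-3}\int\mathsf M\,a_1^\dagger a_2^\dagger a_4a_3\dd\mu .$$
Apply $e^{i\tau E}A_+$ to the symbol $\int\vp(v)a_v^\dagger a_v\dd v$. The result is the same quartic expression, with $\mathsf M$ replaced by $i\mathsf M\,\Delta\vp\,e^{i\tau\mathsf E}$. Here
$$\Delta\vp=\vp_3+\vp_4-\vp_1-\vp_2,\qquad 2\mathsf E=|p_1|^2+|p_2|^2-|p_3|^2-|p_4|^2 .$$
Take the commutator with $i\mathcal V$, and contract all four legs in the quasi-free state with occupation $f$. Per volume $(2\pi)^3$ this gives
$$I_\tau(f)=-\frac1{4(2\pi)^6}\int\mathsf M^2\Delta\vp\,e^{i\tau\mathsf E}\big(f_3f_4\tilde f_1\tilde f_2-f_1f_2\tilde f_3\tilde f_4\big)\dd\mu .$$
By Step 1 of Lemma \ref{L:gen}, $A_-$ consists of the terms with three contractions. Pairing the two remaining legs with a function $g$ amounts to varying one of the four lines. So $\int g\,\Theta_0\vp\dd v$ is the derivative of $\int_0^\infty I_\tau(f)\dd\tau$ at $f=n$ in the direction $g$.

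The exchange $(p_1,p_2)\leftrightarrow(p_3,p_4)$ replaces $e^{i\tau\mathsf E}$ by $\cos\tau\mathsf E$, whose integral over $\tau>0$ is $\pi\delta(\mathsf E)$. Put $p_1=v$, $p_2=v_*$ and $p_3=v-re$. Then $\delta(\mathsf E)\dd p_3=\frac12|(v-v_*)\cdot e|\dd e$, and $\frac\pi2(2\pi)^{-6}=(128\pi^5)^{-1}$. Hence $\int_0^\infty I_\tau(f)\dd\tau=\int\vp\,Q(f)\dd v$, which gives $\Theta_0\vp=\LL\vp$.
\end{proof}

If $u^\ld\to u$ in $\KK$ and the kernels $J_\ld u^\ld$ are real, then the path $J_\ld S_\ld(\ld^2s)u^\ld$ is admissible. Indeed, $S_\ld(t)u^\ld$ approaches a compact subset of $\KK$, uniformly for $t\le t_0$.

\subsection{Creation and absorption of legs}
For a path $\psi$ of level $k$ put
$$\TT\psi(s)=\ld\int_0^se^{i(s-s')E}(a_+\otimes1)\psi(s')\dd s' .$$
Since $a_+$ is $\Lambda_{123}$ times a bounded operator, \eqref{D2} gives
\begin{equation}\label{T1e}
\|\TT\psi(s)\|^2\le C\ld^2\int_0^s\|\psi(s')\|^2\dd s' .
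\end{equation}
If $i$ and $j$ are old, $R_{ij}$ commutes with $a_+$ and with the energy of the new legs. The same argument then gives
\begin{equation}\label{T2e}
\|R_{ij}e^{i\tau E}\TT\psi(s)\|^2\le C\ld^2\int_0^s\|Re^{i(\tau+s-s')E}\psi(s')\|^2\dd s' .
\end{equation}

\begin{lemma}\label{L:create}
Let $\psi$ be an admissible path of level $k$, outgoing if $k\ge4$. Then $\ld\int_0^se^{i(s-s')E}A_+\psi(s')\dd s'$ is outgoing.
\end{lemma}

\begin{proof}
It suffices to check (C1)--(C4) for $\TT\psi$, for all choices of legs. Condition (C1) follows from \eqref{T1e}, because $P$ is conserved.

(C2). If $S$ contains all or none of the new legs, the cutoff passes through $a_+$, and we use \eqref{T1e}. Otherwise choose new legs $i\in S$ and $l\notin S$. The Hilbert--Schmidt bound in leg $i$ gives $\|\chi_\eta(P_S-c)\la x_i-x_l\ra^{-2}\|\le C\eta^{3/2}$. On the other hand, $\chi_\eta^2(P_S-c)$ is an average of translations multiplied by phases, so \eqref{D1} also applies. Thus
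$$\|\Lambda_{123}\,\chi_\eta^2(P_S-c)e^{i\tau E}\Lambda_{123}\|\le C\min\{\eta^3,\la\tau\ra^{-3/2}\}.$$
The integral of this bound is $O(\eta)$. By the $TT^*$ argument, $\|\chi_\eta(P_S-c)\TT\psi\|^2\le C_\psi\eta$.

(C3). For an old leg use \eqref{T1e}. For a new leg $j$, we may first insert a smooth compactly supported cutoff $\vartheta(p_0)$, at a small cost by \eqref{T1e} and (C3). By \eqref{aplus}, $\la p_j\ra a_+\vartheta(p_0)$ is again $\Lambda_{123}$ times a bounded operator. So $\la p_j\ra\TT\vartheta\psi$ is bounded.

(C4). A pair of old legs exists only if $k\ge4$. For such a pair, integrate \eqref{T2e} in $\tau$ and use (C4) for $\psi$. If one leg of the pair is new, \eqref{D1} gives
$$\|R_{ij}e^{i\tau E}\TT\psi(s)\|\le C_\psi\ld\min\{\la\tau\ra^{-1/2},T\la\tau\ra^{-3/2}\}.$$
The square of the right side has integral $O(\ld^2\log T)$.
\end{proof}

Now take an initial family of level $k_0$. It is either outgoing, or $k_0=2$ and it is real and of the form $J_\ld u^\ld$ with $u^\ld$ convergent in $\KK$. We solve the triangular system
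\begin{equation}\label{sys}
\psi_k'=(iE+\ld^2\Theta)\psi_k+\ld A_+\psi_{k-2},\qquad k=k_0,k_0+2,\dots,
\end{equation}
with $\psi_{k_0-2}=0$, with this initial value for $\psi_{k_0}$, and with $\psi_k(0)=0$ for $k>k_0$.

\begin{lemma}\label{L:sys}
For each $k$, the quantities $\sup_{s\le T}\|\psi_k(s)\|$ and $\|R\psi_k\|_{L^2(0,T)}$ are bounded as $\ld\to0$. For $k\ge4$ the paths $\psi_k$ and $\Theta\psi_k$ are outgoing.
\end{lemma}

\begin{proof}
The bounds follow by induction from Lemma \ref{L:disp} and Gronwall's inequality, if we treat $\ld^2\Theta\psi_k$ as a source in $L^1(0,T)$.

Conditions (C1)--(C4) are stable under $e^{i\tau E}$ for $\tau\ge0$, and under uniform limits in norm; for (C4) this uses \eqref{D2}. We claim that they are also stable under $\Theta$ when $k\ge4$. Only (C4) needs a proof, since $\Theta$ is a multiplication operator.

Let $g=\int_0^{\tau_0}\gamma_\tau\dd\tau$. It differs from the full integral by $O(\tau_0^{-1/2})$ in the supremum norm. Write $\gamma_\tau(p_0)$ as an integral in $q=p_1-p_0$ and $p_3$. Derivatives of the phase in $p_0$ are $O(\tau|q|)$, and \eqref{aplus} decays rapidly in $q$. Hence $g$ is bounded in $C^2_b$, uniformly in $\ld$. It follows that $\la x_1-x_2\ra^{-2}g(p_j)\la x_1-x_2\ra^2$ is bounded, and so $\|R_{12}g(p_j)\chi\|\le C_{\tau_0}\|R_{12}\chi\|$ for all $\chi$. Letting $\ld\to0$ and then $\tau_0\to\infty$ proves the claim.

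Finally, expand the solution of \eqref{sys} in its Dyson series in $\ld^2\Theta$, which converges uniformly on $[0,T]$. The first term is outgoing, by assumption or by Lemma \ref{L:create} and induction. Hence so is every term.
\end{proof}

The next lemma says that three legs are absorbed only just after they have been created together. The sole exception is on level two, where $D_2$ produces the non-diagonal part of $\LL$.

\begin{lemma}\label{L:absorb}
For $A\in\{A_-,A_+^*\}$ and $k\ge k_0$,
$$\lim_{\ld\to0}\int_0^T\|\ld A\psi_{k+2}(s)-\ld^2\Theta^A\psi_k(s)\|\dd s=0 .$$
\end{lemma}

\begin{proof}
By \eqref{sys},
$$\ld A\psi_{k+2}(s)=\ld^2\sum_{c=0}^3\int_0^sD_c(\tau)\psi_k(s-\tau)\dd\tau+\ld^3\int_0^sAe^{i(s-s')E}\Theta\psi_{k+2}(s')\dd s' .$$
The last term is $o(\ld)$ in $L^2(0,T)$, by Minkowski's inequality and (C4) for $\Theta\psi_{k+2}$. The term $c=0$ occurs only if $k\ge4$. It is $o(\ld)$ in $L^2(0,T)$ by \eqref{T2e} with $\tau=0$ and (C4). Both terms are therefore $o(1)$ in $L^1(0,T)$.

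Consider $c=3$, and also $c=2$ when $k=2$. Equation \eqref{sys} gives $\|e^{i\tau E}\psi_k(s-\tau)-\psi_k(s)\|\le C_{k,\psi}\ld\tau$. By \eqref{Dc} and dominated convergence, these terms equal $\ld^2\Theta^A\psi_k(s)$ up to $o(1)$ in $L^1(0,T)$.

It remains to treat $c=1,2$ for $k\ge4$. By \eqref{Dc}, it suffices to show that $\ld^2\int_0^T\|D_c(\tau)\psi_k(s)\|\dd s\to0$ for each fixed $\tau$. Each term absorbs a new leg $i$ together with an old leg, say $4$. By (C3) we may insert smooth compactly supported cutoffs $\vartheta$ in $p_0$ and $p_4$. So it suffices to estimate $Y\psi_k$, where
$$Y=\la x_i-x_4\ra^{-2}e^{i\tau E}(a_+\otimes1)\vartheta(p_0)\vartheta(p_4).$$

We claim that $Y(x_0-x_4)$ is bounded. Commute $x_0-x_4$ to the left. Passing $a_+$ turns it into $x_i-x_4$, and produces a tangential derivative of the kernel. Passing $e^{i\tau E}$ produces $\tau\nabla h(p_i)$ and $\tau\nabla h(p_4)$. These terms are bounded, by \eqref{aplus} and the cutoffs, and the claim follows. By the symmetry of $\psi_k$,
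$$\|Y\psi_k\|^2\le C_{\tau,\vartheta}\|\la x_1-x_2\ra^{-1}\psi_k\|^2\le C_{\tau,\vartheta}\|\psi_k\|\,\|\la x_1-x_2\ra^{-2}\psi_k\| .$$
Moreover,
$$\|\la x_1-x_2\ra^{-2}\psi_k\|\le\|\chi_\eta(p_1+p_2)\psi_k\|+C_\eta\|R\psi_k\| .$$
The time average of $\|R\psi_k\|$ is $O(\ld)$ by Lemma \ref{L:sys}. Let $\ld\to0$ and then $\eta\to0$, and use (C2).
\end{proof}

\begin{proposition}\label{P:step}
There is $t_0>0$, independent of $k_0$, such that for all $t\in[0,t_0]$
$$U(t\ld^{-2})W\psi_{k_0}(0)-W\psi_{k_0}(t\ld^{-2})\in\OO .$$
\end{proposition}

\begin{proof}
{\bf Step 1. High levels are small.} Put $y_k(t)=\limsup_{\ld\to0}\sup_{s\le t\ld^{-2}}\|\psi_k(s)\|^2$. We have
$$\frac{\rm d}{{\rm d}s}\|\psi_{k+2}\|^2=2\ld^2{\rm Re}\la\psi_{k+2},\Theta\psi_{k+2}\ra+2\ld\,{\rm Re}\la A_+^*\psi_{k+2},\psi_k\ra .$$
Lemma \ref{L:absorb} with $A=A_+^*$, the bound \eqref{lin} and Fatou's lemma give
$$y_{k+2}(t)\le C(k+2)\int_0^t(y_{k+2}+y_k)\dd t',\qquad y_{k_0}(t)\le y_{k_0}(0)e^{Ck_0t}.$$
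By induction,
\begin{equation}\label{high}
y_{k_0+2j}(t)\le y_{k_0}(0)\,e^{C(k_0+2j)t}\,\frac{(Ct)^j}{j!}\prod_{l=1}^j(k_0+2l)\le y_{k_0}(0)\,C^{k_0}(Ct)^j .
\end{equation}

{\bf Step 2. The residual.} Let $\ell=k_0+2j$ and $\Psi=\psi_{k_0}+\dots+\psi_\ell$. The residual $g-\mathcal A\Psi$ in \eqref{duh} equals
$$\sum_{k<\ell}\big(\ld^2\Theta\psi_k-\ld A_-\psi_{k+2}\big)-\ld A_-\psi_{k_0}-\ld^2A_{\rm r}\Psi-\ld A_0\Psi+\big(\ld^2\Theta\psi_\ell-\ld A_+\psi_\ell\big).$$
The sum is $o(1)$ in $L^1(0,T)$ by Lemma \ref{L:absorb}. The second term vanishes if $k_0=2$. Otherwise it is $o(1)$ in $L^1$, because (C4) for $\psi_{k_0}(0)$ and $\Theta\psi_{k_0}$ gives $\|R\psi_{k_0}\|_{L^2}\to0$. The third term is $O(\ld)$ in $L^1$ by Lemmas \ref{L:gen} and \ref{L:sys}.

The remaining terms need Proposition \ref{P:smooth}. The term $\ld A_0\Psi=\ld R^*a'R\Psi$ contributes at most $C_\ell\ld\|R\Psi\|_{L^2}\to0$ to \eqref{duh}. The term $\ld A_+\psi_\ell=\ld R^*a\psi_\ell$ contributes at most $C^\ell y_\ell(t_0)^{1/2}$ in the limit. So does $\ld^2\Theta\psi_\ell$, by \eqref{W1}. By \eqref{high},
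$$\limsup_{\ld\to0}\big\|U(t\ld^{-2})W\psi_{k_0}(0)-W\Psi(t\ld^{-2})\big\|\le C^{k_0}y_{k_0}(0)^{1/2}(Ct_0)^{j/2}.$$
Fix $t_0$ with $Ct_0<1$ and let $j\to\infty$. The terms of $\Psi$ above level $k_0$ are outgoing by Lemma \ref{L:sys}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

{\bf Step 1. All kinetic times.} If $\psi$ is outgoing, Proposition \ref{P:step} and Lemma \ref{L:sys} show that $U(t\ld^{-2})W\psi\in\OO$ for $t\le t_0$. Since $U$ is unitary and $t_0$ does not depend on the level, $\OO$ is invariant under $U(t\ld^{-2})$ for $t\le t_0$. It is therefore invariant for all $t\ge0$.

Now apply the case $k_0=2$ repeatedly, starting from \eqref{FJ}. At each step the level two component converges in $\KK$, by Lemma \ref{L:two}, and the remainder stays in $\OO$. Thus
\begin{equation}\label{struct}
F_t(\vp)-WJ_\ld S_\ld(t)u^\ld\in\OO\qquad\text{for every }t\ge0 .
\end{equation}

By \eqref{W2}, every element of $\OO$ is asymptotically orthogonal to $F_0(\psi)$. Using \eqref{W2} again, with Lemma \ref{L:two} and Plancherel's theorem, we get
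$$\la F_0(\psi),F_t(\vp)\ra\to\int\psi\,(S(t)\vp)\,n\tilde n\dd x\dd v .$$
The limit is real. Stationarity and complex conjugation now give the convergence of the covariance, for either order of the times.

For the rest of the proof we may assume $t_j\ge0$, by stationarity. Put $G_j=F_{t_j}(\vp_j)$ and fix $\eta>0$. By \eqref{struct} there are finite sums $X_j$ of Wick polynomials with admissible kernels such that
\begin{equation}\label{approx}
\limsup_{\ld\to0}\|G_j-X_j\|_{\mathcal H}\le\eta .
\end{equation}
Changing the kernels by at most $\ld$ in norm, we may take them to be real Schwartz kernels. Each $X_j$ then conserves the particle number and is bounded and symmetric on every sector. So it defines a self-adjoint operator.

\smallskip
{\bf Step 2. The approximants have Gaussian moments.} Let $\psi$ be admissible, and regard it as an operator from a nonempty proper set $S$ of legs to the remaining legs. We claim that its operator norm tends to zero.

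By (C1) we may restrict $\psi$ to $|P|\le r$, for any fixed $r>0$. Cut the ranges of $P_S$ and $P_{S^c}$ into cubes of side $r$. Each cube on one side is coupled to a bounded number of cubes on the other. Hence the operator norm is at most $C\sup_c\|\chi_r(P_S-c)\psi\|+o(1)$, and (C2) proves the claim.

Consider a diagram in $\omega(W\psi_1\cdots W\psi_N)$, with all $\psi_i$ admissible. Arrange the kernels in any linear order, and insert each block directly after the first kernel that it meets. Each block then has legs on both sides, and the value of the diagram is a composition of operators. It is bounded by the product of the norms \eqref{block} of the blocks and the operator norms of the kernels. The latter are at most $\|\psi_i\|$.

If some block has four or more legs, the diagram is $O(\ld)$. If all blocks are pairs and some kernel is joined to two different kernels, choose an order that places it between them. The diagram then tends to zero by the claim. In the remaining diagrams the kernels are contracted completely in pairs. These diagrams factorize without signs, because all levels are even. Therefore
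\begin{equation}\label{wick}
\omega(X_{j_1}\cdots X_{j_N})-\sum_{\text{pairings}}\ \prod_{\{a<b\}}\omega(X_{j_a}X_{j_b})\to0 .
\end{equation}

Pass to a subsequence along which $\omega(X_iX_j)\to\Sigma_{ij}$. We claim that
\begin{equation}\label{char}
\omega\big(e^{iX_1}\cdots e^{iX_m}\big)\to\exp\Big(-\frac12\sum_j\Sigma_{jj}-\sum_{i<j}\Sigma_{ij}\Big).
\end{equation}
Replace the exponentials by Taylor polynomials, one at a time from the left. Suppose the first $j-1$ factors have been replaced, with product $Y$. The factors to the right of $e^{iX_j}$ are unitary. So the error in truncating $e^{iX_j}$ at order $N$ is at most $\|X_j^NY^*\Omega\|/N!$. By \eqref{wick}, its limit is at most $C_YC_\Sigma^N/\sqrt{N!}$. The series of the limiting moments converges absolutely to the right side of \eqref{char}, which proves the claim.

\smallskip
{\bf Step 3. Return to the true field.} We work in finite volume, with Hilbert--Schmidt norms. In a joint eigenbasis of $H_L$ and $\mathcal N$, two states with equal particle number satisfy
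$$|\sqrt{\rho_a}-\sqrt{\rho_b}|\le\frac\beta2|E_a-E_b|\max\{\sqrt{\rho_a},\sqrt{\rho_b}\}.$$
Since $G_j$ is self-adjoint and conserves $\mathcal N$, it follows that $\|G_j\Omega-\Omega G_j\|\le\beta\|[H_L,F_0(\vp_j)]\Omega\|$. As $L\to\infty$, the right side tends to $\beta\|W\mathcal GJ_\ld u_j^\ld\|$, which is $O(\ld)$ by Lemma \ref{L:gen}. Taking adjoints gives $\|\Omega(G_j-X_j)\|=\|(G_j-X_j)\Omega\|$. Hence, by \eqref{approx},
$$\limsup_{\ld\to0}\lim_L\|G_j\Omega-\Omega X_j\|\le\eta .$$

Left multiplication by $G_j$ and right multiplication by $X_j$ are commuting self-adjoint operators on the Hilbert--Schmidt space. The joint spectral theorem and $|e^{ia}-e^{ib}|\le|a-b|$ give
$$\|e^{iG_j}\Omega-\Omega e^{iX_j}\|\le\|G_j\Omega-\Omega X_j\| .$$
Move the factors across $\Omega$ one at a time, starting with $e^{iG_m}$. We obtain
$$\limsup_{\ld\to0}\lim_L\big\|e^{iG_1}\cdots e^{iG_m}\Omega-\Omega e^{iX_1}\cdots e^{iX_m}\big\|\le m\eta .$$
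Pairing with $\Omega$ shows that the expectations of the two products differ by at most $m\eta$ in the limit. By \eqref{approx} and Step 1, $\Sigma_{ij}$ differs from $\E\,\zeta_{t_i}(\vp_i)\zeta_{t_j}(\vp_j)$ by $O(\eta)$. Since $\eta$ and the subsequence are arbitrary, \eqref{char} proves \eqref{main}. \qed

\section{Proof of Theorem \ref{T2}}

{\bf Step 1. Scaling.} Put $v=\vep p$. Then $n(p)=\vep^3f^\vep(v)$ with $f^\vep=(e^{|v|^2/2}-\theta\vep^3)^{-1}$, and $\LL$ becomes $\vep^3\LL^\vep$, where
$$\LL^\vep\vp=\int B^\vep f^\vep_*\,\frac{(1+\theta\vep^3f^{\vep\prime})(1+\theta\vep^3f_*^{\vep\prime})}{1+\theta\vep^3f^\vep}\,\Delta\vp\dd e\dd v_* .$$
By Theorem \ref{T1}, $F^\vep$ converges to the Gaussian process \eqref{cov} with operator $\LL^\vep$ and weight $M^\vep=f^\vep(1+\theta\vep^3f^\vep)$. It remains to show that these covariances converge.

We have $M^\vep/M\to1$ uniformly. Hence the semigroups $e^{t(i\xi\cdot v+\LL^\vep)}$ are uniformly bounded on $L^2(M\dd v)$. By dominated convergence in $\xi$, it suffices to prove their strong convergence for each fixed $\xi$.

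\smallskip
{\bf Step 2. Convergence of the generators.} Let $\vp\in C_c^\infty(\R^3)$. It is proved in \cite[Section 2.2]{HLP} that $|\int B^\vep\Delta\vp\dd e|\le C_\vp|v-v_*|^{-1}$, and that for $v\ne v_*$
$$\int B^\vep\Delta\vp\dd e\to\kappa\,\mathsf a(v-v_*):\big(D^2\vp+(D^2\vp)_*\big)-4\kappa\,\frac{(v-v_*)\cdot(\nabla\vp-(\nabla\vp)_*)}{|v-v_*|^3}.$$
An integration by parts shows that the integral of this limit against $M_*$ is $\LL_{\rm L}\vp$.

The quotient in $\LL^\vep$ is $1+O(\vep^3)$. Since $|\Delta\vp|\le C_\vp|v-v'||v-v_*'|$, polar coordinates give $\int B^\vep|\Delta\vp|\dd e\le C_\vp\vep^{-1}\int_0^\infty r^2\widehat\phi^2\dd r$. So the quotient contributes an error $O(\vep^2)$. By dominated convergence, $\LL^\vep\vp\to\LL_{\rm L}\vp$ in $L^2(M\dd v)$.

\smallskip
{\bf Step 3. A core.} We may assume $\kappa>0$. Write $\LL_{\rm L}=\kappa(\LL_1+\LL_2)$, where
$$\LL_1\vp=M^{-1}\nabla\cdot\big(M(\mathsf a*M)\nabla\vp\big),\qquad\LL_2\vp=8\pi M\vp-\int\Big(\frac2{|v-v_*|}-v_*\cdot\mathsf a(v-v_*)v_*\Big)M_*\vp_*\dd v_* .$$
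The operator $\LL_2$ is bounded on $L^2(M\dd v)$, by the Cauchy--Schwarz inequality. The matrix $\mathsf a*M$ is smooth, bounded and positive definite.

Suppose that $u\in L^2(M\dd v)$ solves $(1+i\xi\cdot v-\kappa\LL_1)u=0$ in distributions. Then $u$ is smooth by ellipticity. Testing with $\vartheta(v/r)^2\bar uM$, for a cutoff $\vartheta$, gives $\|\vartheta(\cdot/r)u\|\le Cr^{-1}\|u\|$. Hence $u=0$.

So the closure of the dissipative operator $i\xi\cdot v+\kappa\LL_1$ on $C_c^\infty$ generates a semigroup. Adding the bounded operator $\kappa\LL_2$ does not change the core. The Trotter--Kato theorem and Step 2 complete the proof. \qed

\section{Appendix}

Here we prove Proposition \ref{P:gibbs}, using Ginibre's path representation \cite{G}.

Let $\mathbb W^{j\beta}_{x,y}$ be the unnormalized Wiener measure on paths from $x$ to $y$ in time $j\beta$. Define measures on open paths and on loops by
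$$\nu_{x,y}=\sum_{j\ge1}\theta^{j-1}z^j\,\mathbb W^{j\beta}_{x,y},\qquad\nu=\sum_{j\ge1}\theta^{j-1}\frac{z^j}j\int\mathbb W_{x,x}^{j\beta}\dd x .$$
A path $\gamma_a$ of duration $j_a\beta$ consists of $j_a$ strands, each parametrized by $[0,\beta]$. Let $u_{ab}\ge0$ be the sum of $\int_0^\beta V(\gamma(s)-\gamma'(s))\dd s$ over the strands $\gamma$ of $\gamma_a$ and $\gamma'$ of $\gamma_b$. Let $u_a\ge0$ be $\ld$ times the corresponding sum over pairs of strands of $\gamma_a$, plus the trap term $L^{-2}\int|\gamma_a|^2$.

The connected functions in finite volume are
\begin{equation}\label{gin}
\kappa_m(x;y)=\sum_{\pi\in S_m}\theta^\pi\sum_{N\ge0}\frac1{N!}\int\prod_{a=1}^m\nu_{x_a,y_{\pi(a)}}({\rm d}\gamma_a)\prod_{a=m+1}^{m+N}\nu({\rm d}\gamma_a)\ \mathcal U(\gamma_1,\dots,\gamma_{m+N}),
\end{equation}
provided that the series converges absolutely. Here $\mathcal U$ is the connected part of $\exp(-\sum u_a-\ld\sum_{a<b}u_{ab})$. By the tree formula \cite{BK},
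$$\mathcal U=\sum_{\mathsf T}\prod_{ab\in\mathsf T}(-\ld u_{ab})\int_{[0,1]^{\mathsf T}}\exp\Big(-\sum_au_a-\ld\sum_{a<b}s_{ab}^{\mathsf T}u_{ab}\Big)\dd s .$$
The sum runs over the trees on the $r=m+N$ paths, and $s^{\mathsf T}_{ab}\in[0,1]$ is the minimum of the edge parameters on the path from $a$ to $b$ in $\mathsf T$. Since $V\ge0$, the exponential is at most $1$.

First drop the trap. Write each open path as a straight line plus a Brownian bridge from $0$ to $0$. Apply at most $30$ derivatives in each endpoint, so that their total number is at most $D=60m$. Put $J=\sum_aj_a$. A derivative falls on a Gaussian density, on a factor $V$ that is already present, or on the exponent, which has at most $J^2$ terms. This produces at most $(CDJ^2)^D$ terms. Each factor $V$ receives at most $120$ derivatives. The factors taken from the exponent are bounded in the supremum norm.

Multiply by the weight $(1+{\rm diam}\{x_a,y_a\})^{30}$. It is bounded by the product of the corresponding weights for the diameters of all paths and for the arguments of $V$ on all tree edges. Now fix $x_1$, and integrate over the translations of the paths, from the leaves of the tree to its root. An edge $ab$ gives a factor $C\ld j_aj_b$. The shape and displacement of path $a$ give a factor $Cz^{j_a}j_a^C$. By Cayley's formula, $\sum_{\mathsf T}\prod_{ab\in\mathsf T}j_aj_b=J^{r-2}\prod_aj_a$.

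The weighted $L^1$ norm of the derivative of $\kappa_m$ is therefore at most
$$m!\,(CD)^D\sum_{N\ge0}\frac{C^r\ld^{r-1}}{N!}\sum_{j_1,\dots,j_r}J^{r+2D}\prod_az^{j_a}j_a^C .$$
Since $z<1$, we have $J^{r+2D}\le C^{r+D}r!\,(2D)!\,z^{-J/2}$. Also $r!/N!\le2^rm!$. For small $\ld$ the sum is thus at most $\ld^{m-1}((2m)!)^C$.

For $m=1$, the term $N=0$ with $e^{-u_1}$ replaced by $1$ is the free two-point function. The rest is $O(\ld)$ in the same norm. Taking Fourier transforms gives part (b) for the series without the trap.

Finally keep the trap and fix all endpoints. The first derivatives of the trap term are bounded by $C(j_au_a)^{1/2}/L$, and its second derivatives by $Cj_a/L^2$. The powers of $u_a$ are absorbed by $e^{-u_a}$. We integrate as before over the positions of the loops, and bound the remaining tree edges in the supremum norm. This gives a summable majorant for \eqref{gin} and its derivatives, uniformly in $L\ge1$. Dominated convergence yields part (a), and identifies the limit with the series without the trap. That series is invariant under translations and rotations. \qed

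\end{document}
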